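\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rem}[teo]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Finiteness of totally geodesic submanifolds in regular covers.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $M=\Gamma\backslash X$ be a real or complex hyperbolic manifold of finite volume. Here $X$ is the hyperbolic space of dimension $n\geq 2$ over $\RR$ or $\CC$, and $\Gamma$ is a torsion-free lattice in the identity component $G$ of its isometry group. We call {\it special submanifold} of $M$ a connected, complete, immersed, totally geodesic submanifold of finite volume and of real dimension at least $2$. If $M$ is arithmetic and has one proper special submanifold, it has a dense family of them. Conversely, $M$ is arithmetic as soon as it has infinitely many maximal proper ones \cite{MM}, \cite{BFMS1}, \cite{BFMS2}, \cite{BU}.

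In infinite volume one expects finiteness. For geometrically finite hyperbolic $3$-manifolds this is known by the work of McMullen, Mohammadi and Oh (\cite{MMO}, Theorem B.1) and of Benoist and Oh (\cite{BO}, Theorem 1.5). Mj \cite{Mj} treats compact surfaces in $3$-manifolds with finitely generated fundamental group; see also \cite{Mi} for recent work in higher dimension.

These results leave open the case of the regular covers $N\backslash X$ of $M$. The group $N$ is then usually infinitely generated, and the deck group $Q=\Gamma/N$ can contain any given countable group \cite{AMO}. Up to deck transformations, the totally geodesic submanifolds of finite volume and dimension at least $2$ in the cover are the special submanifolds $S$ of $M$ for which $\pi_1S$ has finite image in $Q$. The problem is to decide whether an infinite quotient of $\Gamma$ can virtually kill the fundamental groups of infinitely many maximal special submanifolds. We know of no earlier answer for arbitrary $Q$, even for surfaces in $3$-manifolds. The superrigidity theorems of \cite{BFMS1}, \cite{BFMS2} require a linear target. In the complex case, the theory of Shafarevich maps \cite{Ko} only controls subvarieties through a very general point.

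We say that a special submanifold $S$ is {\it large} if

a) $M$ is real and $\dim S>n/2$, or

b) $M$ and $S$ are complex and $\dim_{\CC}S\geq n/2$.

\noindent Our main result is the following.

\begin{teo}\label{teo1}
Let $\rho:\Gamma\rightarrow Q$ be a homomorphism onto an arbitrary group. There are finitely many large special submanifolds $Z_1,\dots,Z_r$, with $\rho(\pi_1Z_j)$ finite, such that every large special submanifold $S$ with $\rho(\pi_1S)$ finite is contained in one of the $Z_j$. The same holds with ``amenable image'' in place of ``finite image''.
\end{teo}

In particular, {\it an infinite regular cover of a hyperbolic $3$-manifold of finite volume contains only finitely many totally geodesic surfaces of finite area, up to deck transformations.} The same is true of totally geodesic complex curves in the infinite regular covers of a ball quotient of dimension $2$.

Behind Theorem \ref{teo1} lies a statement about invariant measures. A sequence of proper special submanifolds is called {\it strict} if no proper special submanifold contains infinitely many of its terms.

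\begin{teo}\label{teo2}
Let $(S_i)$ be a strict sequence of large special submanifolds. Let $\Gamma$ act by homeomorphisms on a compact Hausdorff space $Y$, and suppose that the action is not faithful. If each $\pi_1S_i$ preserves a probability measure on $Y$, then so does $\Gamma$.
\end{teo}

To obtain Theorem \ref{teo1}, one reduces to the case of a strict sequence for which the groups $\rho(\pi_1S_i)$ are finite. Theorem \ref{teo2} shows that every compact $Q$-space carries an invariant measure, so $Q$ is amenable. One concludes by using the fact that the $S_i$ are covers of bounded degree of a family of expanders.

This last step needs no condition on the dimension, and it gives two further results. The definition of an exact group is recalled in section \ref{exact}; amenable groups, hyperbolic groups and linear groups are exact \cite{BrO}, \cite{GHW}. We say that a property holds for {\it almost all} special submanifolds if the exceptions are contained in finitely many proper special submanifolds. We write $\ncl{A}$ for the normal closure of $A$ in $\Gamma$.

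\begin{teo}\label{teo3}
If $Q$ is exact, Theorem \ref{teo1} holds with the word ``large'' removed.
\end{teo}

\begin{teo}\label{teo4}
For almost all special submanifolds $S$, of any dimension, the group $\Gamma/\ncl{\pi_1S}$ has Kazhdan's property (T).
\end{teo}

\begin{cor}\label{cor5}
a) Let $\gamma\in\Gamma$, $\gamma\neq1$. For almost all large special submanifolds $S$, the group $\Gamma/\ncl{\gamma,\pi_1S}$ is finite.

b) Let $Q$ be a quotient of $\Gamma$ with property (T). For almost all large special submanifolds $S$, the image of $\pi_1S$ has finite index in $Q$.
\end{cor}

Our proofs are not effective. We do not address the optimality of the dimension condition in Theorem \ref{teo1}; by Theorem \ref{teo3}, it can only matter for non-exact groups.

\bigskip

The second part collects what we need about special submanifolds: their equidistribution, which rests on the theorems of Ratner \cite{Ra} and Mozes--Shah \cite{MS}, and their uniform spectral gap. The use of these equidistribution theorems to prove that a family of special subvarieties has finitely many maximal elements is due to Clozel and Ullmo \cite{CU}. The third part contains the main new point. We show that almost every large plane is recurrent in every regular cover other than $X$, and we deduce from this a rigidity statement for measures on bundles over $\Gamma\backslash G$. The theorems are proved in the fourth part. There, the passage from invariant objects for the groups $\pi_1S_i$ to an invariant measure on a bundle follows \cite{BFMS1} and \cite{MM}. The idea that a group in which the loops of an expander are killed tends to be Kazhdan, and not exact, is Gromov's \cite{Gr}; see also \cite{Si}.

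\section{Preliminaries on special submanifolds}\label{section2}

{\bf Notations.} Let $\KK=\RR$ or $\CC$ and $f=\dim_\RR\KK$. We identify $X$ with the unit ball of $\KK^n$, with origin $o$ and distance given by
\begin{equation}\label{distance}
\cosh d(x,y)=\frac{|1-\langle x,y\rangle|}{\sqrt{(1-|x|^2)(1-|y|^2)}}.
\end{equation}
The scalar product is linear in the first variable. The exponent of volume growth of $X$ is $\delta=fn+f-2$. The group $G$ is simple with trivial centre. We put $\Omega=\Gamma\backslash G$ and write $\mu_G$ for its invariant probability measure.

A {\it plane} is a complete totally geodesic subspace of $X$ of real dimension at least $2$. The planes fall into finitely many $G$-orbits, called {\it types}. A plane is either the intersection of $X$ with an affine $\KK$-subspace or, when $\KK=\CC$, a totally real plane. The large ones are those of the first kind whose real codimension $m$ satisfies $2m\leq\delta$.

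Given a type, we fix a plane $P_0$ of that type through $o$. We write $L$ for its stabilizer and $H$ for the connected non-compact simple normal subgroup of $L$; it is locally isomorphic to $SO(k,1)$ or $SU(k,1)$. The group $H$ is transitive on the unit tangent bundle $T^1P_0$, has limit set $\partial P_0$, and fixes no point of $X\cup\partial X$. Moreover $L$ is the normalizer of $H$, and $L/H$ is compact. We fix a non-trivial one-parameter unipotent subgroup $U=(u_t)$ of $H$.

If $P$ is a plane, $\Lambda_P$ denotes its stabilizer in $\Gamma$. The special submanifolds are the quotients $S=\Lambda_P\backslash P$ of finite volume, with $P$ taken up to the action of $\Gamma$. Thus $\pi_1S=\Lambda_P$ is defined up to conjugacy. The translates of such a plane $P$ under $\Gamma$ form a locally finite family. We say that $S$ is contained in $Z$ if the corresponding planes can be chosen nested. We write $\mu_S$ for the Liouville probability measure on $T^1S$, and also for its images in $S$ and in $T^1M$. The geodesic defined by a unit tangent vector $v$ is written $t\mapsto x_t=x_t(v)$.

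We shall often use the theorem of Howe and Moore \cite{HM}: the coefficients of a unitary representation without invariant vectors of a connected simple Lie group with finite centre vanish at infinity. In particular $H$ is ergodic on $(\Omega,\mu_G)$, and an $H$-ergodic invariant probability measure is $U$-ergodic.

\begin{lem}\label{strict}
a) Suppose that a property of special submanifolds holds for $M$ but not for almost all special submanifolds. Then there is a strict sequence of exceptions.

b) Let $(S_i)$ be a sequence of distinct special submanifolds. After passing to a subsequence, there is a special submanifold $Z$ such that the $S_i$ give rise to a strict sequence $(S_i')$ in $Z$, or in its orientation cover, where $\pi_1S_i'$ has finite index in $\pi_1S_i$.
\end{lem}

{\it Proof.} If $\Lambda_P\backslash P$ is special, $P$ is the smallest totally geodesic subspace containing the axes of a suitable finite set of loxodromic elements of $\Lambda_P$. So there are at most countably many proper special submanifolds $Z_1,Z_2,\dots$. For (a), choose an exception $S_i$ contained in none of $Z_1,\dots,Z_i$.

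For (b), let $Z=\Lambda_P\backslash P$ have minimal dimension among the special submanifolds containing infinitely many $S_i$. Keep only these $S_i$, discard the one that may be equal to $Z$, and choose their planes $P_i$ inside $P$. Only finitely many translates of $P$ contain $P_i$, so $\Lambda_{P_i}\cap\Lambda_P$ has finite index in $\Lambda_{P_i}$. Hence $P_i$ defines a proper special submanifold of $Z$, and of its orientation cover. The sequence obtained is strict by the minimality of $Z$.

\subsection{Homogeneous measures}

Let $S=\Lambda_P\backslash P$ be special, with $P=gP_0$. The orbit $\Gamma gL\simeq\Lambda_P\backslash gL$ is closed in $\Omega$ and carries an $L$-invariant probability measure. We choose an $H$-invariant, $H$-ergodic probability measure $\nu_S$ on this orbit. Its image in $T^1S$ is $\mu_S$. Indeed, averaging $\nu_S$ over the stabilizer in $L$ of a vector of $T^1P_0$ does not change this image, and gives the $L$-invariant measure.

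We use the following results (\cite{DM}, Theorem 6.1, and \cite{MS}, Theorem 1.1).

\begin{teo}[Dani--Margulis, Mozes--Shah]\label{MoSh}
a) Given a compact set $C\subset\Omega$ and $\eta>0$, there is a compact set $C'\subset\Omega$ such that, for $x\in C$ and $T>0$, the set of $t\in[0,T]$ with $xu_t\notin C'$ has measure at most $\eta T$.

b) Let $\nu_i$ be $U$-invariant and $U$-ergodic probability measures on $\Omega$ converging weakly to a probability measure $\nu$. Let $J$ be the stabilizer of $\nu$ in $G$. Then $\supp(\nu)$ is a single $J$-orbit, and there are $e_i\in G$ tending to $1$ such that $\supp(\nu_i)\subset\supp(\nu)e_i$ for all large $i$.
\end{teo}

The next proposition is well known (compare \cite{CU}, \cite{BFMS1}, \cite{BFMS2}).

\begin{prop}\label{equi}
Let $(S_i)$ be a strict sequence of special submanifolds of the same type. Then $\nu_{S_i}$ converges weakly to $\mu_G$.
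\end{prop}

{\it Proof.} The manifold $M$ has a compact subset whose complement lifts to a disjoint union of open horoballs. A plane is connected and lies in no horoball. So every $H$-orbit meets a fixed compact subset of $\Omega$, and each $\nu_{S_i}$ has a $U$-generic point in a fixed compact neighbourhood of that set. By Theorem \ref{MoSh} (a), the sequence $(\nu_{S_i})$ is tight.

Let $\nu$ be the limit of a subsequence. Its stabilizer $J$ contains $H$. Suppose that $J\neq G$. The identity component $J^0$ is a proper connected subgroup of $G$ with no fixed point in $X\cup\partial X$. By \cite{CG}, \S4.4, there is a plane $P_1\neq X$ on which $J^0$ acts transitively, and $\partial P_1$ is the limit set of $J^0$. Hence $J$ preserves $P_1$. Write $\supp(\nu)=\Gamma gJ$. This orbit has finite volume, so $gP_1$ defines a proper special submanifold $Z$.

Choose $\Gamma g_i\in\supp(\nu_{S_i})$, so that $g_iP_0$ is a plane above $S_i$. For large $i$ we have $g_iH\subset\Gamma gJe_i$. Since $\Gamma$ is countable and $H$ is connected, Baire's theorem gives $e_iHe_i^{-1}\subset J^0$. Comparing limit sets, we get $e_iP_0\subset P_1$. As $g_i\in\Gamma gJe_i$, the plane $g_iP_0$ lies in a $\Gamma$-translate of $gP_1$. So $S_i\subset Z$ for infinitely many $i$, which is excluded. Therefore $J=G$ and $\nu=\mu_G$.

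\medskip

Let $D\subset X$ be a Borel set of representatives for the action of $\Gamma$, lying between a Dirichlet domain and its interior. Define $\theta:X\rightarrow\Gamma$ by $x\in\theta(x)D$, so that $\theta(\gamma x)=\gamma\theta(x)$. For $t\in\ZZ$, the formula
$$
c_t(v)=\theta(x_0(v))^{-1}\theta(x_t(v))
$$
defines a map $c_t:T^1M\rightarrow\Gamma$.

\begin{cor}\label{laws}
Let $(S_i)$ be a strict sequence, and let $\phi_i:\Gamma\rightarrow[0,1]$ converge pointwise to $\phi$. Then for each $t$
$$
\int\phi_i(c_t)\,d\mu_{S_i}\longrightarrow\int\phi(c_t)\,d\mu_M .
$$
\end{cor}

{\it Proof.} Applying Proposition \ref{equi} to each type, we see that $\mu_{S_i}\rightarrow\mu_M$ on $T^1M$. The map $c_t$ is locally constant on an open set of full $\mu_M$-measure. So its law under $\mu_{S_i}$ converges to its law under $\mu_M$, pointwise on $\Gamma$ and hence in $\ell^1(\Gamma)$. The corollary follows.

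\subsection{Arithmeticity and spectral gap}

If $M$ contains a strict sequence, it has infinitely many maximal proper special submanifolds. The main theorems of \cite{BFMS1} and \cite{BFMS2} (see also \cite{MM}, \cite{BU}) therefore give:

\begin{teo}[Bader--Fisher--Miller--Stover]\label{arith}
If $M$ contains a strict sequence of special submanifolds, then $\Gamma$ is arithmetic.
\end{teo}

We also need property $(\tau)$, whose proof was completed by Clozel \cite{Cl} after work of Selberg, Burger--Sarnak \cite{BS} and others. The uniformity with respect to the rational structure is recorded in \cite{EMV}, \S6.7, and \cite{EMMV}, \S4.

\begin{teo}[Burger--Sarnak, Clozel]\label{tau}
Fix a connected semisimple Lie group with exactly one non-compact simple factor, and let $P$ be its symmetric space. There is $\lambda_0>0$ with the following property. Let $\bH$ be a simply connected almost $\QQ$-simple group whose group of real points is the given group, and let $\Delta\subset\bH(\QQ)$ be a congruence subgroup. Then the spectrum of the Laplacian on the functions of mean zero in $L^2(\Delta\backslash P)$ is contained in $[\lambda_0,\infty)$.
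\end{teo}

If $F$ is a bounded Borel map from a special submanifold $S$ to a separable real Hilbert space, we put
$$
{\cal E}(F)=\int_{T^1S}\|F(x_1)-F(x_0)\|^2\,d\mu_S .
$$
The lattice $\Gamma$ need not be a congruence subgroup. This is the reason for the positivity hypothesis in the next statement.

\begin{prop}\label{concentration}
Suppose that $\Gamma$ is arithmetic. There are $c_*,\eta_*>0$ with the following property. Let $S$ be a special submanifold, and let $F$ satisfy $\|F(x)\|=1$ and $\langle F(x),F(x')\rangle\geq0$ for all $x,x'\in S$. If ${\cal E}(F)\leq\eta_*$, then
$$
\Big\|\int F\,d\mu_S\Big\|^2\geq c_* .
$$
\end{prop}

{\it Proof.} There are a semisimple $\QQ$-group $\bG\subset GL_l$ and a surjection $p:\bG(\RR)^0\rightarrow G$ with compact kernel such that $\Gamma$ is commensurable with $\Gamma_c=p(\bG(\ZZ)\cap\bG(\RR)^0)$. Put $b=[\Gamma_c:\Gamma\cap\Gamma_c]$. Let $S=\Lambda\backslash P$, let $\overline\Lambda$ be the stabilizer of $P$ in $\Gamma_c$, and put $\overline S=\overline\Lambda\backslash P$.

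We first show that $\overline S$ has a spectral gap independent of $S$. The stabilizer of $P$ in $\bG(\RR)^0$ has Lie algebra ${\mathfrak h}\oplus{\mathfrak c}$, with ${\mathfrak h}$ simple and non-compact and ${\mathfrak c}$ the Lie algebra of a compact group. It is the normalizer of ${\mathfrak h}$, and its intersection with $\bG(\ZZ)$ is a lattice in it. The Zariski closure of this lattice is defined over $\QQ$. By Borel's density theorem, its real Lie algebra is ${\mathfrak h}\oplus{\mathfrak c}'$ with ${\mathfrak c}'\subset{\mathfrak c}$. Let $\bH$ be the simply connected cover of the almost $\QQ$-simple factor whose real Lie algebra contains ${\mathfrak h}$. Then $\bH(\RR)$ is connected and has one non-compact simple factor. The inverse image $\Delta$ of $GL_l(\ZZ)$ in $\bH(\QQ)$ is a congruence subgroup, and it maps into $\overline\Lambda$. So $\Delta\backslash P$ is a finite cover of $\overline S$. Since $\dim\bH\leq\dim\bG$, there are only finitely many possibilities for $\bH(\RR)$. Theorem \ref{tau} gives a gap $\lambda_0>0$ for $\overline S$ which depends only on $\Gamma$.

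The operator $A$ of averaging over spheres of radius $1$ in $P$ is a function $a(\lambda)$ of the Laplacian, where $a(\lambda)$ is the value at radius $1$ of the spherical function of eigenvalue $\lambda$. This function is continuous, tends to $0$ at infinity, and is smaller than $1$ for $\lambda>0$. Also ${\cal E}(F)=2\langle(1-A)F,F\rangle$. So there is $C$, independent of $S$, such that every bounded Borel map $\overline F$ from $\overline S$ to a Hilbert space satisfies
\begin{equation}\label{poincare}
\int\|\overline F\|^2-\Big\|\int\overline F\Big\|^2\leq C\,{\cal E}(\overline F).
\end{equation}

Now view $F$ as a function on $P$, and let $\overline F(x)$ be the mean of $F(\gamma x)$ over $\gamma\in(\Lambda\cap\Gamma_c)\backslash\overline\Lambda$. This mean has at most $b$ terms. They are unit vectors with non-negative scalar products, so $\|\overline F(x)\|^2\geq1/b$. Moreover $\int\overline F=\int F$, and ${\cal E}(\overline F)\leq{\cal E}(F)$ by convexity. By (\ref{poincare}) we may take $c_*=1/(2b)$ and $\eta_*=1/(2bC)$.

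\section{Large planes and normal subgroups}\label{section3}

In this part $N\neq\{1\}$ is a normal subgroup of $\Gamma$, and $P_0\neq X$ is a large plane. Its real codimension $m$ satisfies
\begin{equation}\label{codim}
f\leq m\leq fn-2,\qquad m\leq\delta/2 .
\end{equation}
Arithmeticity is not used here. The implied constants depend only on $\Gamma$ and $N$.

\subsection{Large planes and return to compact sets}

It is known that the conjugates of a non-trivial element force the critical exponent of $N$ to be at least $\delta/2$ (see \cite{FS}, \cite{Ja}). We need to know in addition that the resulting orbit points are well spaced.

\begin{lem}\label{points}
For every sufficiently small $\epsilon>0$ there is a finite subset $\Xi_\epsilon$ of the unit sphere $\partial X$ such that:

a) $|\Xi_\epsilon|\gg\epsilon^{-\delta/2}$.

b) $|1-\langle\xi,\xi'\rangle|\geq\epsilon$ for distinct $\xi,\xi'\in\Xi_\epsilon$.

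c) For $\xi\in\Xi_\epsilon$, the point $y_\xi=(1-50\epsilon^2)^{1/2}\xi$ is at distance $O(1)$ from the orbit $N o$.
\end{lem}

{\it Proof.} The set of points of $\partial X$ fixed by $N$ is closed, proper and $\Gamma$-invariant, hence empty. By compactness there is a finite set $N_0\subset N$ with no common fixed point in $\partial X$. It follows that for every $x\in X$ there is $\alpha\in N_0$ such that the segment $[x,\alpha x]$ passes at distance $O(1)$ from $o$. Otherwise a sequence of counterexamples $x$ would accumulate at a point of $\partial X$ fixed by $N_0$.

Write $\epsilon=e^{-2t}$. For $t$ large, the number of $\gamma\in\Gamma$ with $t-1\leq d(o,\gamma o)\leq t$ is $\gg e^{\delta t}=\epsilon^{-\delta/2}$, by the asymptotic formula for lattice points in balls \cite{EM}. For each such $\gamma$ choose $\alpha$ as above for $x=\gamma^{-1}o$, and put
$$
z_\gamma=\gamma\alpha\gamma^{-1}o\in No,\qquad\xi_\gamma=z_\gamma/|z_\gamma| .
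$$
The segment $[o,z_\gamma]=\gamma[x,\alpha x]$ passes at distance $O(1)$ from $\gamma o$, and has length $2t+O(1)$. Since $d(o,y_{\xi_\gamma})=2t+O(1)$, property (c) holds for $\xi_\gamma$. Moreover the point $(\tanh t)\xi_\gamma$ is at distance $O(1)$ from $\gamma o$.

If $|1-\langle\xi_\gamma,\xi_{\gamma'}\rangle|<\epsilon$, formula (\ref{distance}) gives
$$
\cosh d\big((\tanh t)\xi_\gamma,(\tanh t)\xi_{\gamma'}\big)\leq1+\epsilon\cosh^2t\leq2,
$$
and so $d(\gamma o,\gamma'o)=O(1)$. For a given $\gamma$ this leaves $O(1)$ possibilities for $\gamma'$. We can therefore select a positive proportion of the $\gamma$ so that (b) holds.

\begin{lem}\label{count}
For $\xi\in\Xi_\epsilon$ and $\epsilon\leq r\leq4$, the number of $\xi'\in\Xi_\epsilon$ with $|\xi-\xi'|\leq r$ is
$$
\ll(r/\epsilon)^{f-1}+r^{fn-1}\epsilon^{-\delta/2}.
$$
In particular $|\Xi_\epsilon|\ll\epsilon^{-\delta/2}$.
\end{lem}

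{\it Proof.} If $\KK=\RR$, the set $\Xi_\epsilon$ is $\sqrt\epsilon$-separated in a sphere of dimension $\delta=n-1$, and the bound is clear.

Let $\KK=\CC$. The function $|1-\langle\cdot,\cdot\rangle|^{1/2}$ is a distance on the sphere, so the sets
$$
B(\xi')=\{\zeta\in\partial X:\ |1-\langle\zeta,\xi'\rangle|<\epsilon/4\},\qquad\xi'\in\Xi_\epsilon,
$$
are disjoint. Each has measure $\gg\epsilon^n$ (\cite{Ru}, 5.1.2 and 5.1.4). If $|\xi-\xi'|\leq r$ and $\zeta\in B(\xi')$, then $|\zeta-\xi'|\leq\sqrt\epsilon$ and $|\zeta-\xi|\leq r+\sqrt\epsilon$. For $r\geq\sqrt\epsilon$ this gives the bound $O(r^{2n-1}\epsilon^{-n})$. For $r\leq\sqrt\epsilon$ we use the identity
$$
1-\langle\zeta,\xi\rangle=(1-\langle\zeta,\xi'\rangle)+(1-\langle\xi',\xi\rangle)-\langle\zeta-\xi',\xi-\xi'\rangle .
$$
It shows that $|\mathrm{Im}\langle\zeta,\xi\rangle|\leq3r$. Together with $|\zeta-\xi|\leq2\sqrt\epsilon$, this confines $\zeta$ to a set of measure $O(r\epsilon^{n-1})$, and we get the bound $O(r/\epsilon)$.

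The last assertion is the case $r=2$, since $f-1\leq\delta/2$.

\medskip

We now apply the second moment method, as in Kaufman's proof \cite{Ka} of Marstrand's projection theorem.

\begin{prop}\label{recurrence}
For almost every $g\in G$ there is a compact set $B\subset N\backslash G$ such that $\{h\in H:\ Ngh\in B\}$ has infinite Haar measure.
\end{prop}

{\it Proof.} Choose a $\KK$-linear subspace $W\subset\KK^n$ of real dimension $m$ uniformly at random, and then a point $w$ uniformly in the ball of radius $1/2$ of $W$. Let $p_W$ be the orthogonal projection onto $W$, and put
$$
P=\{x\in X:\ p_Wx=w\}.
$$
This is a random plane of the type of $P_0$. Its law is absolutely continuous with respect to the invariant measure class on $G/L$.

For $\xi\in\Xi_\epsilon$ let $E_\xi$ be the event $|p_W\xi-w|\leq\epsilon$. The probability that $|p_W\xi|\leq1/4$ is a positive constant, so $\Prob(E_\xi)\gg\epsilon^m$. For a unit vector $v$, the probability that $|p_Wv|\leq s$ is $O(s^m)$. Since $E_\xi\cap E_{\xi'}$ implies $|p_W(\xi-\xi')|\leq2\epsilon$, we get
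$$
\Prob(E_\xi\cap E_{\xi'})\ll\epsilon^m\min\Big(1,\frac{\epsilon}{|\xi-\xi'|}\Big)^m .
$$
We sum over $\xi'$, using Lemma \ref{count} with the radii $r=2^j\epsilon\leq4$. By (\ref{codim}),
$$
\sum_{\xi'}\min\Big(1,\frac{\epsilon}{|\xi-\xi'|}\Big)^m
\ll\sum_r\Big((r/\epsilon)^{f-1-m}+r^{fn-1-m}\epsilon^{m-\delta/2}\Big)
\ll1+\epsilon^{m-\delta/2}\ll\epsilon^{m-\delta/2}.
$$
So the number of $\xi$ for which $E_\xi$ occurs has mean $\gg\epsilon^{m-\delta/2}$ and second moment $\ll\epsilon^{2m-\delta}$. By the Cauchy--Schwarz inequality it is non-zero with probability $\gg1$. Let $\epsilon$ run through a sequence tending to $0$. With positive probability, there are infinitely many $\epsilon$ in the sequence for which some $E_\xi$ occurs.

Let us check that $E_\xi$ implies $d(y_\xi,P)=O(1)$ when $\epsilon$ is small. Write $y=y_\xi$ and put
$$
a=w-p_Wy,\qquad e=\xi-p_W\xi,\qquad x=y+a-\langle a,\xi\rangle\frac{e}{|e|^2}.
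$$
We have $|a|\leq2\epsilon$ and $\langle e,\xi\rangle=|e|^2\geq1/2$. Therefore $p_Wx=w$, the vector $x-y$ is orthogonal to $\xi$, and $|x-y|\leq5\epsilon$. It follows that $1-|x|^2\geq25\epsilon^2$, so $x\in P$. By (\ref{distance}), $\cosh d(x,y)\leq\sqrt2$.

By Lemma \ref{points} (c), there is thus a set of positive measure of $g\in G$ such that $gP_0$ passes at bounded distance from infinitely many points of $No$. Since $P_0=Ho$, these $g$ belong to the set
$$
R=\{g\in G:\ (Ngh_j)\mbox{ is bounded in $N\backslash G$ for some sequence $h_j\rightarrow\infty$ in $H$}\}.
$$
The set $R$ is Borel and right $H$-invariant. It is left $\Gamma$-invariant because $N$ is normal. As $H$ is ergodic on $\Omega$, it has full measure. If $g\in R$, the points $Ngh_j$ lie in a compact set $B_0$, and we take $B=B_0C$ for a compact neighbourhood $C$ of $1$ in $H$.

\subsection{Measures on flat bundles}

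Let $Y$ be a compact metrizable space on which $\Gamma$ acts by homeomorphisms, with $N$ acting trivially. Put
$$
\Omega_Y=\Gamma\backslash(G\times Y),
$$
for the diagonal action. The group $G$ acts on the right on $\Omega_Y$, and the projection $\Omega_Y\rightarrow\Omega$ is proper and equivariant. In this section $\sigma$ is an $H$-invariant probability measure on $\Omega_Y$ whose image in $\Omega$ is $\mu_G$.

Two nearby points of $\Omega_Y$ do not in general lie on the same $G$-orbit. Recurrence in $N\backslash G$ provides nearby points that do.

\begin{lem}\label{pairs}
Let $J\neq G$ be a closed subgroup containing $H$, and let $E\subset\Omega_Y$ be a Borel set with $\sigma(E)>0$. Every neighbourhood of $1$ in $G$ contains an element $g'\notin J$ for which there is $z\in E$ with $zg'\in E$.
\end{lem}

{\it Proof.} Let ${\mathfrak j}$ be the Lie algebra of $J$, and let $\alpha\in N$, $\alpha\neq1$. The set of $g\in G$ such that $g^{-1}\alpha g$ normalizes ${\mathfrak j}$ is real analytic. It is not all of $G$, because the conjugates of $\alpha$ generate $G$ and ${\mathfrak j}$ is not an ideal. So it has measure zero, and almost every $g$ satisfies
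\begin{equation}\label{generic}
g^{-1}Ng\cap J=\{1\}.
\end{equation}

Since $N$ acts trivially on $Y$, the space $(N\backslash G)\times Y$ is a regular cover of $\Omega_Y$. Let $\widehat\sigma$ be the lift of $\sigma$. It is $H$-invariant, and its image in $N\backslash G$ is Haar measure. We can choose a relatively compact open set $V\subset G$, with $V^{-1}V$ inside the given neighbourhood, such that the set
$$
\widehat E=\{(Ng,y):\ g\in V,\ g\mbox{ satisfies (\ref{generic})},\ \Gamma(g,y)\in E\}
$$
has positive $\widehat\sigma$-measure. Let $C\subset H$ be a compact set containing $H\cap V^{-1}V$.

Suppose that $\widehat E\cap\widehat Eh=\emptyset$ for all $h\in H\setminus C$. Then for every point $z$ the set $\{h:\ zh\in\widehat E\}$ lies in a left translate of $C$. As $H$ is unimodular, for any compact $B\subset N\backslash G$ we get
$$
\int_{\widehat E}\int_H1_{B\times Y}(zh)\,dh\,d\widehat\sigma(z)
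=\int_{B\times Y}\int_H1_{\widehat E}(zh^{-1})\,dh\,d\widehat\sigma(z)
\leq\mathrm{vol}(C)\,\mathrm{vol}(B)<\infty .
$$
Letting $B$ run through an exhaustion of $N\backslash G$, we contradict Proposition \ref{recurrence}.

So there are $g\in V$, $y\in Y$ and $h\in H\setminus C$ such that $(Ng,y)$ and $(Ngh,y)$ both lie in $\widehat E$. Choose $\alpha\in N$ with $\alpha gh\in V$, and put
$$
g'=(g^{-1}\alpha g)h\in V^{-1}V .
$$
Since $h\notin C$ we have $\alpha\neq1$, and so $g'\notin J$ by (\ref{generic}). The points $z=\Gamma(g,y)$ and $zg'=zh$ both belong to $E$.

\medskip

With this lemma we can apply Ratner's argument of polynomial divergence, in the form given to it by Einsiedler \cite{Ei}, although $\Omega_Y$ is not homogeneous.

\begin{teo}\label{rigid}
The measure $\sigma$ is $G$-invariant. Consequently $\Gamma$ preserves a probability measure on $Y$.
\end{teo}

{\it Proof.} Since $\mu_G$ is $H$-ergodic, almost all the ergodic components of $\sigma$ project to $\mu_G$. We may therefore assume that $\sigma$ is $H$-ergodic, hence $U$-ergodic. Let $J\supset H$ be its stabilizer, a closed subgroup of $G$, and suppose that $J\neq G$. Let ${\mathfrak r}$ be an $\Ad(H)$-invariant complement of the Lie algebra of $J$ in that of $G$. Fix a norm on ${\mathfrak r}$, and $\eta>0$ such that
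\begin{equation}\label{transverse}
\exp(r)\notin J\quad\mbox{for } r\in{\mathfrak r},\ 0<|r|\leq\eta .
\end{equation}
By the theorems of Birkhoff and Egorov, there is a Borel set $K$ with $\sigma(K)>0.99$ such that, for each $\varphi\in C_c(\Omega_Y)$,
\begin{equation}\label{birkhoff}
\frac1T\int_0^T\varphi(zu_t)\,dt\longrightarrow\sigma(\varphi)\quad\mbox{uniformly for }z\in K .
\end{equation}

We first find points $z_j$ and $z_j'=z_j\exp(r_j)$ in $K$, with $r_j\in{\mathfrak r}\setminus\{0\}$ tending to $0$. The map $(s,r)\mapsto s\exp(r)$ from $J\times{\mathfrak r}$ to $G$ is a diffeomorphism near $(1,0)$. Let $O$ be a small coordinate ball around $1$ in $J$, and normalize a Haar measure of $J$ so that $O$ has measure $1$. Let $E$ be the set of $z$ for which
$$
O_z=\{s\in O:\ zs\in K\}
$$
has measure greater than $0.9$. Since $\sigma$ is $J$-invariant, Fubini's theorem gives $\sigma(E)>0.9$. By Lemma \ref{pairs} there are $z,zg'\in E$ with $g'\notin J$ as close to $1$ as we wish. For $s\in O$ write
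$$
g's=\chi(s)\exp(r(s)),\qquad\chi(s)\in J,\quad r(s)\in{\mathfrak r}.
$$
Here $r(s)\neq0$, because $g'\notin J$. As $g'\rightarrow1$, the map $r$ tends uniformly to $0$ and $\chi$ tends to the identity in the $C^1$ topology. So for $g'$ close to $1$ the set $\chi(O_{zg'})\cap O$ has measure greater than $1/2$, and it meets $O_z$. For a suitable $s$, the points $z\chi(s)$ and $zg's=z\chi(s)\exp(r(s))$ are then both in $K$. This gives the required pairs.

We have
\begin{equation}\label{drift}
z_j'u_t=z_ju_t\exp(\Ad(u_{-t})r_j).
\end{equation}
If $r_j$ is fixed by $\Ad(U)$, then (\ref{birkhoff}) and (\ref{drift}) show that $\exp(r_j)\in J$. For large $j$ this contradicts (\ref{transverse}). So for large $j$ the polynomial $t\mapsto\Ad(u_{-t})r_j\in{\mathfrak r}$ is not constant. Let $T_j>0$ be the first time at which its norm equals $\eta$. Then $T_j\rightarrow\infty$. The polynomials
$$
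q_j(\tau)=\Ad(u_{-\tau T_j})r_j
$$
have bounded degree and are bounded by $\eta$ on $[0,1]$. Along a subsequence they converge uniformly on $[0,1]$ to a polynomial $q$ with values in ${\mathfrak r}$, and $|q(1)|=\eta$.

Let $\varphi\in C_c(\Omega_Y)$, put $\varphi'(z)=\varphi(z\exp q(1))$, and let $0<\beta<1$. By (\ref{birkhoff}), the means of $\varphi(z_j'u_t)$ and of $\varphi'(z_ju_t)$ over $[\beta T_j,T_j]$ tend to $\sigma(\varphi)$ and $\sigma(\varphi')$ respectively. By (\ref{drift}) we obtain
$$
|\sigma(\varphi)-\sigma(\varphi')|\leq\sup_{\beta\leq\tau\leq1}\ \sup_{z\in\Omega_Y}|\varphi(z\exp q(\tau))-\varphi(z\exp q(1))| .
$$
The right-hand side tends to $0$ as $\beta\rightarrow1$. So $\exp q(1)\in J$, which contradicts (\ref{transverse}). Hence $J=G$.

The lift of $\sigma$ to $G\times Y$ is now invariant under right translations by $G$. It is therefore the product of Haar measure with a finite non-zero measure on $Y$. The lift is also $\Gamma$-invariant, so this measure on $Y$ is $\Gamma$-invariant.

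\section{Proof of the theorems}

In sections \ref{exact} and \ref{kazhdan} the special submanifolds have any type. Whenever a strict sequence $(S_i)$ is given, we write $S_i=\Lambda_i\backslash P_i$. The lattice $\Gamma$ is then arithmetic by Theorem \ref{arith}, and the constants $c_*$ and $\eta_*$ of Proposition \ref{concentration} are available.

\subsection{Strict sequences and exact quotients}\label{exact}

\begin{lem}\label{invariant}
Let $(S_i)$ be a strict sequence. Let $\phi_i:\Gamma\rightarrow[0,1]$ converge pointwise to a coefficient $\phi(\gamma)=\langle\pi(\gamma)w,w\rangle$ of a unitary representation $\pi$ of $\Gamma$. Suppose that there are $c>0$ and bounded $\Lambda_i$-invariant Borel maps $F_i$ from $P_i$ to real Hilbert spaces such that $\|\int F_i\,d\mu_{S_i}\|^2\geq c$ and
$$
\langle F_i(x),F_i(x')\rangle\leq\phi_i(\theta(x)^{-1}\theta(x'))\quad\mbox{for all }x,x'\in P_i .
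$$
Then $\pi$ has a non-zero invariant vector.
\end{lem}

{\it Proof.} The measure $\mu_{S_i}$ is invariant under the geodesic flow. So for every integer $T\geq1$
$$
c\leq\int\Big\|\frac1T\sum_{t=1}^TF_i(x_t)\Big\|^2d\mu_{S_i}
\leq\frac1{T^2}\sum_{s,t=1}^T\int\phi_i(c_{t-s})\,d\mu_{S_i}.
$$
By Corollary \ref{laws}, the outer inequality remains true with $\phi$ and $\mu_M$ in place of $\phi_i$ and $\mu_{S_i}$. Hence $\int\phi(c_t)\,d\mu_M$ does not tend to $0$ as $|t|\rightarrow\infty$.

This integral is a coefficient of the induced representation $\mathrm{Ind}_\Gamma^G\pi$. Indeed it equals $\langle a_t\Psi,\Psi\rangle$, where $\Psi(g)=\pi(\theta(go))w$ and $(a_t)$ is the group of translations along a geodesic through $o$. By the Howe--Moore theorem the induced representation has a non-zero invariant vector, and therefore so does $\pi$.

\medskip

A countable group $Q$ is {\it exact} if it has the following property (\cite{BrO}, Chapter 5). For every finite set $A\subset Q$ and every $\eta>0$, there are a finite set $B\subset Q$ and probability measures $(\omega_q)_{q\in Q}$ on $Q$ with
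\begin{equation}\label{propA}
\supp(\omega_q)\subset qB,\qquad\|\omega_q-\omega_{qa}\|_1\leq\eta\qquad(q\in Q,\ a\in A).
\end{equation}
Subgroups of exact groups are exact. If $Q$ is amenable, one takes for $B$ a F\o lner set and for $\omega_q$ the uniform measure on $qB$.

\begin{prop}\label{propexact}
Let $\rho:\Gamma\rightarrow Q$ be a homomorphism onto an exact group. Let $(S_i)$ be a strict sequence such that the groups $K_i=\rho(\Lambda_i)$ are amenable. Then $K_i$ has finite index in $Q$ for all large $i$.
\end{prop}

{\it Proof.} If not, we may assume that every $K_i$ has infinite index. Put $\eta=\eta_*/3$ and choose a finite set $A\subset Q$ with $\mu_M\{\rho(c_1)\notin A\}<\eta$. By Corollary \ref{laws} we may assume that the same bound holds for every $\mu_{S_i}$. Let $B$ and $(\omega_q)$ be as in (\ref{propA}).

For $k\in K_i$, the family $(k^{-1}\omega_{kq})_{q\in Q}$ also satisfies (\ref{propA}). Averaging over $k$ with an invariant mean, we obtain a family $(\omega_q^i)$ which satisfies (\ref{propA}) and $\omega_{kq}^i=k\omega_q^i$ for $k\in K_i$. Let $\overline\omega{}_q^{\,i}$ be the image of $\omega_q^i$ in $K_i\backslash Q$, and put
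$$
F_i(x)=\big(\overline\omega{}^{\,i}_{\rho(\theta(x))}\big)^{1/2}\in\ell^2(K_i\backslash Q),\qquad x\in P_i .
$$
This map is $\Lambda_i$-invariant, and its values are non-negative unit vectors. Since $|\sqrt s-\sqrt{s'}|^2\leq|s-s'|$, we have $\|F_i(x_1)-F_i(x_0)\|^2\leq\eta$ whenever $\rho(c_1)\in A$. In all cases this quantity is at most $2$. So ${\cal E}(F_i)\leq3\eta=\eta_*$, and Proposition \ref{concentration} gives
$$
\int\!\!\int\langle F_i(x),F_i(x')\rangle\,d\mu_{S_i}(x)\,d\mu_{S_i}(x')\geq c_* .
$$

The integrand is at most $1$, and it vanishes unless $\rho(\theta(x'))\in K_i\rho(\theta(x))BB^{-1}$. Hence the map $S_i\rightarrow K_i\backslash Q$ induced by $\rho\circ\theta$ takes some value $K_i\rho(\gamma_i)$ on a set of measure at least $c'=c_*/|B|^2$. We replace $P_i$ by $\gamma_i^{-1}P_i$, which conjugates $\Lambda_i$ and $K_i$, and we put $\Gamma_i=\rho^{-1}(K_i)$. The set
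$$
E_i=\{x\in P_i:\ \theta(x)\in\Gamma_i\}
$$
is then $\Lambda_i$-invariant, and its image in $S_i$ has measure at least $c'$.

Along a subsequence, the functions $\phi_i=1_{\Gamma_i}$ converge pointwise to the characteristic function of a subgroup $\Gamma_\infty$. This function is a coefficient of $\ell^2(\Gamma/\Gamma_\infty)$. We have
$$
1_{E_i}(x)1_{E_i}(x')\leq\phi_i(\theta(x)^{-1}\theta(x')),
$$
so Lemma \ref{invariant} applies to the functions $1_{E_i}$. It shows that $\Gamma_\infty$ has finite index in $\Gamma$. Then $\Gamma_\infty$ is finitely generated, so it is contained in $\Gamma_i$ for large $i$ in the subsequence. This is a contradiction.

\subsection{Strict sequences and property (T)}\label{kazhdan}

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$. For a unitary representation $\pi$ put
$$
\Delta_\pi=1-\frac1{|\Sigma|}\sum_{s\in\Sigma}\pi(s).
$$
If $Q$ is a quotient of $\Gamma$, let $\kappa(Q)\in[0,\infty]$ be the infimum of the spectra of the $\Delta_\pi$, where $\pi$ runs through the unitary representations of $Q$ without non-zero invariant vectors. The group $Q$ has property (T) if and only if $\kappa(Q)>0$. Theorem \ref{teo4} is thus contained in the following uniform statement.

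\begin{prop}\label{uniformT}
There is $\kappa_0>0$ such that $\kappa(\Gamma/\ncl{\pi_1S})\geq\kappa_0$ for almost all special submanifolds $S$.
\end{prop}

{\it Proof.} Suppose the contrary. The diagonal argument of Lemma \ref{strict} (a) gives a strict sequence $(S_i)$ with $\kappa(\Gamma/\ncl{\Lambda_i})<1/i$. So there is a unitary representation $\pi_i$ of $\Gamma$, trivial on $\Lambda_i$ and without invariant vectors, such that the spectral subspace of $\Delta_i=\Delta_{\pi_i}$ for $[0,1/i]$ is non-zero. As $\Delta_i$ is injective, we can choose $w_i$ in this subspace with $\langle\Delta_iw_i,w_i\rangle=1$. Then $\|\Delta_iw_i\|^2\leq1/i$.

We pass to the limit as in the usual construction of a harmonic cocycle (see \cite{Sh}). Put $\psi_i(\gamma)=\|\pi_i(\gamma)w_i-w_i\|^2$. The mean of $\psi_i$ over $\Sigma$ is $2$, and $\sqrt{\psi_i}$ is subadditive. So we may assume that $\psi_i$ converges pointwise to a function $\psi$. We have
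$$
\frac1{|\Sigma|}\sum_{s\in\Sigma}\psi_i(\gamma s)=\psi_i(\gamma)+2-2\,\mathrm{Re}\langle\pi_i(\gamma)\Delta_iw_i,\ \pi_i(\gamma)w_i-w_i\rangle ,
$$
and the last term tends to $0$. Thus the mean of $\psi$ over $\gamma\Sigma$ is $\psi(\gamma)+2$. In particular $\psi$ is unbounded.

By dominated convergence we can choose $\tau>0$ such that
$$
2\int(1-e^{-\tau\psi(c_1)})\,d\mu_M<\eta_* .
$$
Put $\phi_i=e^{-\tau\psi_i}$ and $\phi=e^{-\tau\psi}$. The Gaussian kernel on a Hilbert space is positive definite. So there is a map $\Phi_i$ from the space of $\pi_i$ to the unit sphere of a real Hilbert space such that $\langle\Phi_i(a),\Phi_i(a')\rangle=e^{-\tau\|a-a'\|^2}$. Put
$$
F_i(x)=\Phi_i\big(\pi_i(\theta(x))w_i\big),\qquad x\in P_i .
$$
This map takes countably many values. It is $\Lambda_i$-invariant because $\pi_i$ is trivial on $\Lambda_i$, and
$$
\langle F_i(x),F_i(x')\rangle=\phi_i(\theta(x)^{-1}\theta(x'))\geq0 .
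$$
By Corollary \ref{laws}, ${\cal E}(F_i)\leq\eta_*$ for large $i$. Proposition \ref{concentration} then gives $\|\int F_i\,d\mu_{S_i}\|^2\geq c_*$.

The function $\phi$ is positive definite. By Lemma \ref{invariant}, the cyclic representation $\pi$ attached to it has a non-zero invariant vector. On the other hand, choose $\gamma_j$ with $\psi(\gamma_j)\rightarrow\infty$. By subadditivity, $\phi(\alpha\gamma_j\alpha')\rightarrow0$ for all $\alpha,\alpha'\in\Gamma$. So $\pi(\gamma_j)$ tends weakly to $0$, and $\pi$ has no non-zero invariant vector. This contradiction proves the proposition.

\subsection{End of the proofs}

{\it Proof of Theorem \ref{teo2}.} Let $N\neq\{1\}$ be the kernel of the action. We may assume that all the $S_i$ have the type of $P_0$, and we write $P_i=g_iP_0$. Let $\beta_i$ be a $\Lambda_i$-invariant probability measure on $Y$.

Suppose first that $Y$ is metrizable. For $g\in g_iL$, the image in $\Omega_Y$ of the measure $\beta_i$ on $\{g\}\times Y$ depends only on the class $\Lambda_ig$. Integrating it against the measure $\nu_{S_i}$ on $\Lambda_i\backslash g_iL$, we obtain an $H$-invariant probability measure $\sigma_i$ on $\Omega_Y$ which projects to $\nu_{S_i}$. By Proposition \ref{equi}, $\nu_{S_i}\rightarrow\mu_G$. Since $\Omega_Y\rightarrow\Omega$ is proper, a subsequence of $(\sigma_i)$ converges to an $H$-invariant probability measure which projects to $\mu_G$. Theorem \ref{rigid} now gives a $\Gamma$-invariant probability measure on $Y$.

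In general, each finite subset of $C(Y)$ lies in a separable $\Gamma$-invariant unital $C^*$-subalgebra. The spectrum of this subalgebra is a metrizable quotient of $Y$, to which the first case applies. So there is a probability measure on $Y$ whose restriction to the subalgebra is invariant. A weak limit point of these measures, as the finite subset grows, is $\Gamma$-invariant.

\begin{rem}
{\rm The hypothesis that the action is not faithful cannot be removed. If the $S_i$ have dimension $k$ over $\KK$, each $\Lambda_i$ fixes a point of the Grassmannian of $(k+1)$-dimensional subspaces of $\KK^{n+1}$, while $\Gamma$ preserves no probability measure on it. Exceptional submanifolds also do occur in Theorem \ref{teo1}: a two-sided, non-separating, embedded special hypersurface lifts to the infinite cyclic cover that it defines.}
\end{rem}

{\it Proof of Theorems \ref{teo1} and \ref{teo3}.} Let ${\cal F}$ be the family of special submanifolds in question. Its members have finite (resp.\ amenable) image in $Q$, and for Theorem \ref{teo1} they are large. Every member is contained in a maximal one. So we must show that ${\cal F}$ has finitely many maximal elements.

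Suppose that $(S_i)$ is a sequence of distinct maximal elements, and apply Lemma \ref{strict} (b). We obtain a special submanifold $Z$ which properly contains the $S_i$, and a strict sequence $(S_i')$ in $Z'$, where $Z'$ is $Z$ or its orientation cover. The manifold $Z'$ is a real or complex hyperbolic manifold of the kind considered in this text. If the $S_i$ are large in $M$, then $Z$ is large in $M$ and the $S_i'$ are large in $Z'$. Put $Q'=\rho(\pi_1Z')$. The groups $K_i'=\rho(\pi_1S_i')$ are finite (resp.\ amenable).

We claim that $Q'$ is exact. For Theorem \ref{teo3} this holds because $Q'\subset Q$. For Theorem \ref{teo1}, note that $\rho$ is not injective on $\pi_1Z'$, since $\pi_1S_i'$ is not amenable. On any non-empty compact $Q'$-space, each $K_i'$ preserves a probability measure. By Theorem \ref{teo2} applied to $Z'$, so does $Q'$. Hence $Q'$ is amenable, and in particular exact.

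By Proposition \ref{propexact} applied to $Z'$, the group $K_i'$ has finite index in $Q'$ for large $i$. So $Q'$, and with it $\rho(\pi_1Z)$, is finite (resp.\ amenable). Thus $Z\in{\cal F}$, which contradicts the maximality of the $S_i$.

\medskip

{\it Proof of Corollary \ref{cor5}.} If either assertion fails, Lemma \ref{strict} (a) gives a strict sequence of large exceptions $S_i=\Lambda_i\backslash P_i$. Put $Y_i=\Gamma/\ncl{\gamma,\Lambda_i}$ in case (a). In case (b) put $Y_i=Q/\rho(\Lambda_i)$, where $\rho:\Gamma\rightarrow Q$ is the quotient map. These are infinite transitive $\Gamma$-sets, and $\Lambda_i$ fixes a point of $Y_i$. Let $Y_\infty$ be their disjoint union.

The action of $\Gamma$ on $Y_\infty$ is not faithful. In case (a) the element $\gamma$ acts trivially. In case (b) the kernel of $\rho$ is non-trivial, because $\Gamma$ does not have property (T). Theorem \ref{teo2}, applied to the Stone--\v Cech compactification of $Y_\infty$, gives an invariant mean on $Y_\infty$. So the representation $\ell^2(Y_\infty)$ has almost invariant vectors. It has no non-zero invariant vector, since the $Y_i$ are infinite.

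In case (b) this contradicts property (T) for $Q$. In case (a) we may assume, by Proposition \ref{uniformT} and after discarding finitely many terms at the outset, that $\kappa(\Gamma/\ncl{\Lambda_i})\geq\kappa_0$ for all $i$. The spectrum of $\Delta_\pi$ for $\pi=\bigoplus_i\ell^2(Y_i)$ is then contained in $[\kappa_0,2]$, which is again a contradiction.

\end{document}
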